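\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\dc}{\mathcal{O}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\hf}{\mathfrak{h}}
\newcommand{\Cf}{\mathfrak{C}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\defi}{\equiv}

\theoremstyle{plain}
\newtheorem{df}{Definition}[section]
\newtheorem{teo}[df]{Theorem}
\newtheorem{prop}[df]{Proposition}
\newtheorem{cor}[df]{Corollary}
\newtheorem{lemma}[df]{Lemma}
\theoremstyle{definition}
\newtheorem{oss}[df]{Remark}

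\title{An algebraic construction of two-dimensional chromodynamics
and its mass gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Can a non-Abelian gauge theory with dynamical quarks be realized as a net
of local von Neumann algebras on Minkowski space? We show that in two
spacetime dimensions it can, for every compact connected gauge group and
for all quark masses and couplings. The light-front Hamiltonian, with no
cutoff, generates a Poincar\'e covariant, Haag dual net with positive energy
whose vacuum is cyclic for every double cone. Locality follows from a general
theorem on form sums of half-sided translations. We prove that the theory has
a mass gap when the quarks are massive. With massless quarks it has a gap if,
and only if, a coset central charge vanishes, as predicted by Delmastro, Gomis
and Yu. The bounds are explicit: for one massless adjoint Majorana quark the
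square of the gap lies between $9g^2h/2\pi$ and $6g^2h/\pi$, where $h$ is the
dual Coxeter number.
\end{abstract}

\section{Introduction}

Algebraic quantum field theory describes a system by a net of operator
algebras indexed by a poset of spacetime regions. Gauge theories have been
slow to enter this framework. Roberts and Ruzzi \cite{RR} adapted principal
bundles, connections and curvature to posets, with the aim of reaching the
observable algebra of a gauge theory and finding its structural properties.
Later work has produced kinematical nets of non-Abelian holonomies
\cite{CRV}, a universal net for the electromagnetic field \cite{BCRV}, and
criteria that detect gauge fields through a failure of additivity or duality
\cite{CHMP,HSSS}. What has been missing is a non-Abelian example with
dynamical quarks: a net on Minkowski space, in its vacuum representation,
whose time evolution is that of a gauge theory.\smallskip

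This paper provides such examples in two spacetime dimensions. Abelian models
have long been under mathematical control there \cite{FS,BFS}. For
non-Abelian groups with quarks there is a Euclidean approach to the $SU(2)$
theory \cite{KK} and a Hamiltonian treatment on a circle \cite{LS}. Most of
what physicists know, however, comes from the light-front Hamiltonian used
since the work of 't~Hooft \cite{tH,KS}. Numerical studies indicate a mass gap
for massless adjoint quarks \cite{BDK,DKLP}, and Delmastro, Gomis and Yu
\cite{DGY} have given a criterion for a gap with any massless quarks. With
massless quarks and a simple gauge group the coupling only sets the scale, so
there is no small parameter. To our knowledge it has not been proved that this
Hamiltonian belongs to a local relativistic theory, nor that the gap exists.
We prove both statements.\smallskip

After recalling the free quark field on a light front, we turn to the main
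difficulty, which is locality. The Hamiltonian contains an instantaneous
Coulomb interaction, and one must show that it nevertheless moves the algebra
of a half-line into itself. We prove that a suitable version of this property
is preserved under sums of positive quadratic forms, even when these are not
densely defined (Theorem \ref{sum}). The non-Abelian Hamiltonian is the sum of
a free mass term and of $\dim G$ noncommuting Schwinger Hamiltonians, each of
which can be solved exactly.\smallskip

This leads to the net of local algebras (Theorem \ref{net}). All vectors of
finite energy are colour singlets. Colour still leaves a trace in the net,
since the operators localized on a lightlike segment are exactly the gauge
invariant operators of the free quark field.\smallskip

We then study the spectrum. For a simple group with dual Coxeter number $h$
and massless quarks of level $k$, every nonzero value of the squared mass is at
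least
\[
 \frac{g^2}{\pi}\,\frac{(k+2h)^2}{k+h}.
\]
This yields the criterion of \cite{DGY} (Theorem \ref{gap}). Throughout, the
theory is defined by its light-front Hamiltonian; we do not compare it with a
lattice or Euclidean definition. This and other open questions are listed at
the end.

\section{Quarks on the light front}
\label{A}

We fix the notation and collect the facts about free fermions and their
currents that will be needed. They are all standard: see
\cite{Ara,Boc,CKL,Was} for the operator algebras and \cite{GO} for the
currents. Scalar products are antilinear in the first variable, and $\Gamma$
and $\dG$ denote second quantization.

\paragraph{Double cones and gradings :}
We use the coordinates $x^\pm=(x^0\pm x^1)/\sqrt2$. The \emph{light front} is
the line $x^+=0$, with coordinate $x\defi x^-$. Its positive half lies in the
boundary of the wedge
\[
 W\defi\{x^+<0,\ x^->0\},
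\]
whose causal complement is $W'=-W$. A \emph{double cone} is a set
$(W+y_1)\cap(W'+y_2)$ with $y_2-y_1\in W$. The double cones form a poset $K$
under inclusion.

Gauge invariant operators may be fermionic, so our Hilbert spaces carry a
grading operator $\Theta$. For a von Neumann algebra $\N$ stable under
$\mathrm{Ad}\,\Theta$, the \emph{graded commutant} is
$\N^\natural\defi Z\N'Z^*$, where $Z=(1+i\Theta)/(1+i)$. It is spanned by the
homogeneous operators having zero graded commutator with $\N$, and
$\N^{\natural\natural}=\N$.

\paragraph{The data of the theory :}
Let $G$ be a compact connected Lie group acting orthogonally, with finite
kernel, on a finite-dimensional real Euclidean space $V\neq0$. We assume that
$V$ has no nonzero invariant vector, since neutral quarks would be free. Dirac
quarks in a complex representation are included by regarding it as real. The
\emph{mass matrix} is an operator $m\geq0$ on $V$ commuting with $G$; its
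lowest eigenvalue is $m_0$.

Give the Lie algebra an invariant scalar product and write
$\gf=\bigoplus_j\gf_j$. Here the ideals $\gf_j$ are simple or one-dimensional,
and are orthogonal both for the scalar product and for $\mathrm{tr}_V(XY)$. To
each we assign a \emph{coupling} $g_j>0$. For a unit vector $X\in\gf_j$ put
\[
 k_j\defi-\tfrac12\mathrm{tr}_V X^2>0,\qquad
 h_j\defi-\tfrac12\mathrm{tr}_{\gf}(\mathrm{ad}X)^2\geq0 .
\]
If $\gf_j$ is simple and its long roots have squared length $2$, these are the
level and the dual Coxeter number. We fix an orthonormal basis $X^a$ of $\gf$
adapted to the ideals, and write $a\in j$ when $X^a\in\gf_j$.

\paragraph{The quark field :}
Let $\K$ be the fermionic Fock space over
$L^2(\R_+,dp/2\pi)\otimes V_{\C}$, with vacuum $\Om$, graded by the parity of
the particle number. For $f\in L^2(\R,V)$ set
$\hat f(p)=\int f(x)e^{ipx}dx$ and
\[
 \psi(f)\defi\mathsf a^*(\hat f|_{\R_+})+\mathsf a(\hat f|_{\R_+}).
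\]
For an open set $I\subseteq\R$, let $\F(I)$ be the von Neumann algebra
generated by the $\psi(f)$ with $f\in L^2(I,V)$. The group $G$ acts on $\K$
and preserves each $\F(I)$. Translations of the light front are generated by
$P^+\defi\dG(p)$. The dilations $x\mapsto\lambda x$ are implemented by
unitaries $D(\lambda)$, with $D(\lambda)P^+D(\lambda)^*=\lambda P^+$.

If $I$ is a bounded interval or a half-line, then $\Om$ is cyclic and
separating for $\F(I)$ and
\begin{equation}
\label{dual}
 \F(I)^\natural=\F(\R\setminus\overline I).
\end{equation}
The modular group of $(\F(\R_+),\Om)$ is $t\mapsto D(e^{-2\pi t})$.

\paragraph{Currents :}
The elements of the algebraic exterior algebra over
$e^{-p}\C[p]\otimes V_\C$ will be called \emph{polynomial vectors}. They form
a core for $P^+$. They carry a unitary representation $L_n$ of the Virasoro
algebra, of central charge $\frac12\dim V$ and commuting with $G$, such that
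\begin{equation}
\label{Pplus}
 P^+=L_0-\tfrac12(L_1+L_{-1}).
\end{equation}
They are the finite sums of eigenvectors of $L_0$. The eigenspaces of $L_0$
are finite-dimensional, its eigenvalues are nonnegative, and its kernel is
$\C\Om$. It is a second quantized operator, with eigenvalue $\frac12$ on
$e^{-p}\otimes V_\C$.

Identify $\R\cup\{\infty\}$ with the circle by $z=(x-i)/(x+i)$. For $X\in\gf$
and a smooth function $f=\sum f_nz^n$, the colour current
$J^X(f)=\sum f_nJ^X_n$ is an even operator defined on polynomial vectors. It
is covariant under translations and dilations, and the charges $J^X_0$
generate the action of $G$. For real $f$ the current is essentially
self-adjoint, and $e^{iJ^X(f)}\in\F(I)$ if $f$ has compact support in $I$. The
modes $J^a_n\defi J_n^{X^a}$ preserve the polynomial vectors. On these,
$(J^a_n)^*=J^a_{-n}$ and $[L_l,J^a_n]=-nJ^a_{l+n}$. Modes belonging to
different ideals commute, while for $a,b\in j$
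\begin{equation}
\label{KM}
 [J^a_l,J^b_n]=i\sum_cf^{abc}J^c_{l+n}+k_j\,l\,\delta^{ab}\delta_{l+n,0},
 \qquad \sum_{c,d}f^{acd}f^{bcd}=2h_j\delta^{ab},
\end{equation}
with $f^{abc}$ real and totally antisymmetric.

The Sugawara and coset operators are
\begin{equation}
\label{Sug}
 L^{j}_n\defi\frac1{2(k_j+h_j)}\sum_{a\in j}\sum_{l\in\mathbb Z}
 :\!J^a_{-l}J^a_{l+n}\!:\ ,\qquad L'_n\defi L_n-\sum_jL^{j}_n .
\end{equation}
The $L'_n$ commute with the currents. They form a direct sum of unitary lowest
weight representations of the Virasoro algebra, with central charge
\begin{equation}
\label{coset}
 c'\defi\tfrac12\dim V-\sum_j\frac{k_j\dim\gf_j}{k_j+h_j}\ \geq0 .
\end{equation}
In particular $L'_0-\frac12(L'_1+L'_{-1})\geq0$ and
$\|L'_{-2}\Om\|^2=c'/2$. If $c'=0$, all the $L'_n$ vanish.

\paragraph{One current as a free boson :}
Define the Laguerre functions $\ell_n$ by
\begin{equation}
\label{gen}
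 e^{ipx}=\exp\Big(-p\,\frac{1+z}{1-z}\Big)=\sum_{n\geq0}\ell_n(p)z^n,
 \qquad p\geq0,\ |z|<1 .
\end{equation}
Thus $\ell_0=e^{-p}$ and $\ell_1=-2pe^{-p}$. For $n\geq1$, $e^p\ell_n$ is a
real polynomial of degree $n$ vanishing at $0$. Integrating products of the
generating function gives, for $l,n\geq1$,
\begin{equation}
\label{Lag}
 \int_0^\infty\ell_l\ell_n\,\frac{dp}p=\frac{\delta_{ln}}n,\qquad
 \int_0^\infty\ell_l\ell_n\,dp=\delta_{ln}-\tfrac12\delta_{|l-n|,1}.
\end{equation}
The functions $e_n\defi\sqrt{n/p}\;\ell_n$, $n\geq1$, are an orthonormal basis
of $\hf\defi L^2(\R_+,dp)$.

Fix $a\in j$. By (\ref{KM}) the $J^a_n$ satisfy the canonical commutation
relations, and they lower $L_0$ when $n>0$. Hence there is a factorization,
depending on $a$,
\begin{equation}
\label{fact}
 \K=\Gamma(\hf)\otimes\D^a,\qquad
 J^a_n=\sqrt{k_jn}\;\mathsf b(e_n)\otimes1\quad(n\geq1),\qquad
 J^a_0=1\otimes Q^a .
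\end{equation}
Here $\Gamma(\hf)$ is the bosonic Fock space, $\mathsf b$ is its annihilation
operator, and $Q^a$ has pure point spectrum. Consider the neutral subspace
\[
 \K^a\defi\ker J^a_0=\Gamma(\hf)\otimes\ker Q^a .
\]
For real $f\in C_c^\infty(\R)$ and $n\geq1$, Fourier inversion and (\ref{gen})
give $f_n=\int_0^\infty\overline{\hat f}\,\ell_n\,dp/2\pi$. It follows that on
$\K^a$
\begin{equation}
\label{Weyl}
 e^{iJ^a(f)}=e^{i(\mathsf b(\tilde f)+\mathsf b^*(\tilde f))}\otimes1,
 \qquad \tilde f(p)\defi\sqrt{k_jp}\;\hat f(p)/2\pi .
\end{equation}
Let $\Rc_\pm$ be the von Neumann algebras on $\Gamma(\hf)$ generated by these
Weyl operators, with $f$ supported in $\R_\pm$. They are the half-line
algebras of the $U(1)$ current, so $\Rc_+$ is a factor and $\Rc_+'=\Rc_-$. Let
$\varphi$ be an inner function on the upper half-plane with
$\varphi(-p)=\overline{\varphi(p)}$ for real $p$. A theorem of Longo and Witten
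\cite{LW} states that
\begin{equation}
\label{LWe}
 \Gamma(\varphi(p))\,\Rc_+\,\Gamma(\varphi(p))^*\subseteq\Rc_+ .
\end{equation}
We shall use this for $\varphi(p)=e^{-it/p}$ with $t\geq0$.

\section{Causal forms}
\label{B}

This section does not involve the model. We want to add positive generators of
unitary groups that move a von Neumann algebra into itself. Each of our
generators is finite only on a subspace, so we allow completely positive maps
in place of endomorphisms. We prove the addition theorem in that setting and
then recover the endomorphisms.

\subsection{Preliminaries}

Let $\M$ be a von Neumann algebra on a Hilbert space $\K$, with a cyclic and
separating unit vector $\Om$. Denote by $\Cf$ the set of contractions $T$ on
$\K$ for which there is a unital completely positive map $\Phi:\M\to\M$, not
necessarily normal, with
\begin{equation}
\label{ucp}
 TA\Om=\Phi(A)\Om,\qquad A\in\M .
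\end{equation}
The set $\Cf$ is convex, contains $1$ and is closed under products. It is also
weakly closed, because the unital completely positive maps of $\M$ form a
compact set for pointwise weak convergence.

By a \emph{form} we mean a closed positive quadratic form $q$ on $\K$ whose
domain $D(q)$ need not be dense. We put $q=+\infty$ outside $D(q)$. Let $\Pi$
be the projection onto $\overline{D(q)}$, and let $H$ be the positive
self-adjoint operator of $q$ in $\Pi\K$. For $\lambda>0$ set
$R_q(\lambda)\defi(1+i\lambda H)^{-1}\Pi$. Then $v=R_q(\lambda)u$ is the unique
element of $D(q)$ satisfying
\begin{equation}
\label{res}
 \la w,v\ra+i\lambda\,q(w,v)=\la w,u\ra,\qquad w\in D(q).
\end{equation}

\begin{df}
A form $q$ is \textbf{causal} for $(\M,\Om)$ if $e^{-itH}\Pi\in\Cf$ for all
$t\geq0$.
\end{df}

Positive multiples of causal forms are causal. Moreover, $q$ is causal if, and
only if, $R_q(\lambda)\in\Cf$ for all $\lambda>0$. This follows from the
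properties of $\Cf$ and the formulae
\[
 R_q(\lambda)=\int_0^\infty e^{-s}e^{-is\lambda H}\Pi\,ds,\qquad
 e^{-itH}\Pi=\lim_{n\to\infty}R_q(t/n)^n\quad(t>0).
\]

\subsection{Sums of causal forms}

\begin{teo}
\label{sum}
Let $q_1,\dots,q_r$ be causal forms. Then the form $q=q_1+\dots+q_r$, with
domain $\bigcap_jD(q_j)$, is causal.
\end{teo}
\begin{proof}
A finite sum of closed positive forms is closed. Fix $\lambda>0$. For $\eps>0$
put $R_j\defi R_{q_j}(\eps)$ and $\theta\defi r\lambda/(\eps+r\lambda)$, and
define
\[
 S_\eps\defi\Big(1+\frac\lambda\eps\sum_j(1-R_j)\Big)^{-1}
 =(1-\theta)\sum_{n\geq0}\theta^n\Big(\frac1r\sum_jR_j\Big)^n .
\]
The series shows that $S_\eps\in\Cf$. It is therefore enough to prove that
$S_\eps\to R_q(\lambda)$ weakly as $\eps\to0$.

Given $\xi\in\K$, let $u\defi S_\eps\xi$ and $v_j\defi R_ju$. Then
$\|u\|\leq\|\xi\|$ and
\begin{equation}
\label{s1}
 u+\frac\lambda\eps\sum_j(u-v_j)=\xi .
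\end{equation}
By (\ref{res}) we have $\la w,u-v_j\ra=i\eps\,q_j(w,v_j)$ for $w\in D(q_j)$.
Hence
\begin{equation}
\label{s2}
 \la w,u\ra+i\lambda\sum_jq_j(w,v_j)=\la w,\xi\ra,\qquad w\in D(q).
\end{equation}
The choice $w=v_j$ in the preceding identity gives
$\la u,u-v_j\ra=\|u-v_j\|^2+i\eps q_j(v_j)$. So the scalar product of $u$ with
(\ref{s1}) is
\[
 \|u\|^2+\frac\lambda\eps\sum_j\|u-v_j\|^2+i\lambda\sum_jq_j(v_j)
 =\la u,\xi\ra .
\]
The right hand side has modulus at most $\|\xi\|^2$. The real part shows that
$u-v_j\to0$ as $\eps\to0$. Since all the $q_j$ are positive, the imaginary part
shows that $q_j(v_j)\leq\|\xi\|^2/\lambda$ for each $j$.

Thus $v_j$ stays bounded in the Hilbert space $D(q_j)$ with its form norm. Any
sequence $\eps\to0$ has a subsequence along which each $v_j$ converges weakly
in $D(q_j)$, hence weakly in $\K$. As $u-v_j\to0$, these limits are one and the
same vector $u_0$, and $u\to u_0$ weakly. So $u_0\in D(q)$, and (\ref{s2})
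becomes $\la w,u_0\ra+i\lambda q(w,u_0)=\la w,\xi\ra$ in the limit. By
(\ref{res}), $u_0=R_q(\lambda)\xi$, whichever subsequence was taken.
\end{proof}

\begin{lemma}
\label{endo}
Let a compact group $G$ act unitarily and continuously on $\K$, fixing $\Om$
and normalizing $\M$. Let $q$ be a causal form such that $\overline{D(q)}$ is
the space $\K^G$ of invariant vectors, and let $\N$ be the restriction of the
fixed point algebra $\M^G$ to $\K^G$. Then
\[
 e^{-itH}\N e^{itH}\subseteq\N,\qquad t\geq0 .
\]
\end{lemma}
\begin{proof}
Let $T=e^{-itH}\Pi$, and let $\Phi$ be as in (\ref{ucp}). Then $T$ is unitary
on $\K^G$ and $T\Om=\Om$. For $A\in\M^G$ the vector $\Phi(A)\Om$ is invariant.
Since $\Om$ is separating, $\Phi(A)\in\M^G$. Furthermore,
\[
 \la\Om,\Phi(A^*A)\Om\ra=\la\Om,TA^*A\Om\ra=\|A\Om\|^2=\|TA\Om\|^2
 =\la\Om,\Phi(A)^*\Phi(A)\Om\ra .
\]
The operator $\Phi(A^*A)-\Phi(A)^*\Phi(A)$ is positive by the Schwarz
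inequality, so it vanishes. By polarization $\Phi$ is multiplicative on
$\M^G$. Hence $TAB\Om=\Phi(A)TB\Om$ for $A,B\in\M^G$. Averaging over $G$ shows
that $\M^G\Om$ is dense in $\K^G$. Therefore $TAT^*=\Phi(A)$ on $\K^G$.
\end{proof}

\begin{oss}
Groups with the property in Lemma \ref{endo} are the half-sided translations
of Borchers \cite{Bor}. Davidson \cite{Dav} gave criteria for them in terms of
derivations. For two densely defined generators whose sum is essentially
self-adjoint, the addition theorem follows at once from Trotter's formula. Our
generators are not densely defined. The compactness argument above is modelled
on Kato's proof of the product formula for contraction semigroups and
arbitrary forms \cite{Kato}.
\end{oss}

\section{The observable net}
\label{C}

We now define the Hamiltonian of the gauge theory, show that it is causal, and
construct the local algebras. From here on $\M\defi\F(\R_+)$. We write
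$\Hs\defi\K^G$ for the space of \emph{singlets}, and
\[
 \B(I)\defi\F(I)^G|_{\Hs}.
\]
Averaging over $G$ shows that $\Om$ is cyclic in $\Hs$ for $\B(I)$, for every
interval $I$.

\subsection{The Hamiltonian}

In the light-cone gauge, the remaining component of the connection and one
chirality of the quark field obey constraint equations. Solving them leaves the
field $\psi$, and the generator of translations in $x^+$ is formally
\cite{tH,KS,DGY}
\begin{equation}
\label{formal}
 P^-=\dG\Big(\frac{m^2}{2p}\Big)
 +\sum_j\frac{g_j^2}2\sum_{a\in j}\int\big(\partial^{-1}J^a\big)(x)^2\,dx .
\end{equation}
By Gauss' law $\partial^{-1}J^a$ is proportional to the curvature, so the
second term is the Yang--Mills energy. Put $J^a(p)=\int e^{ipx}J^a(x)\,dx$.
Since $[J^a(p),J^a(p)^*]$ is a scalar, the integral in (\ref{formal}) equals
$\pi^{-1}\int_0^\infty J^a(p)^*J^a(p)\,p^{-2}dp$ up to an additive constant.
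It is this expression that we now make precise.

By (\ref{gen}) and (\ref{fact}), on polynomial vectors and for $p>0$,
\begin{equation}
\label{Jp}
 J^a(p)=\sum_{n\geq0}\ell_n(p)J^a_n
 =e^{-p}\,1\otimes Q^a+\sqrt{k_jp}\;\mathsf b(p)\otimes1,
\end{equation}
the sum being finite on each vector. The last expression can be applied to any
$\xi\in\K$. Let $\xi_{r,\nu}$ be the component of $\xi$ with $r$ bosons and
$Q^a=\nu$. For almost all $p$ set
\begin{equation}
\label{comp}
 (J^a(p)\xi)_{r,\nu}\defi\nu e^{-p}\xi_{r,\nu}
 +\sqrt{k_jp(r+1)}\;\xi_{r+1,\nu}(p,\cdot).
\end{equation}
Let $\|J^a(p)\xi\|^2\in[0,\infty]$ be the sum of the squared norms of these
components, and define
\begin{equation}
\label{qs}
 q^a_s(\xi)\defi\int_0^\infty\|J^a(p)\xi\|^2\,\frac{dp}{p^s},
 \qquad s=0,1,2 .
\end{equation}

\begin{lemma}
\label{abel}
Let $a\in j$.\\
(a) On $\K^a$, $q^a_s$ is the form of the self-adjoint operator
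$k_j\,\dG(p^{1-s})\otimes1$.\\
(b) $q^a_2$ is infinite outside $\K^a$, and finite on the polynomial vectors
of $\K^a$.
\end{lemma}
\begin{proof}
(a) is (\ref{comp}) with $\nu=0$. (b) If $q^a_2(\xi)<\infty$, then
$p^{-1/2}(J^a(p)\xi)_{r,\nu}$ is square integrable on $(0,1)$. So is
$\xi_{r+1,\nu}(p,\cdot)$, whereas $p^{-1/2}e^{-p}$ is not. Hence
$\nu\xi_{r,\nu}=0$ for all $r$ and $\nu$, that is, $\xi\in\K^a$. The last
assertion follows from (\ref{Jp}), because $\ell_n(0)=0$ for $n\geq1$.
\end{proof}

\begin{df}
Let $q_m$ be the form of $\dG(m^2/2p)$ on $\K$. The \textbf{energy form} is
\begin{equation}
\label{q}
 q\defi q_m+\sum_j\frac{g_j^2}{2\pi}\sum_{a\in j}q^a_2,
\end{equation}
defined on all vectors where the right hand side is finite. Its self-adjoint
operator is the \textbf{Hamiltonian} $P^-$.
\end{df}

Each summand is closed by Lemma \ref{abel}, so the definition makes sense.

\begin{prop}
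\label{ham}
The closure of $D(q)$ is $\Hs$, and $P^-\Om=0$. On $\Hs$ the operator $P^-$
commutes with $\Theta$ and with the group $e^{itP^+}$, and
$D(\lambda)P^-D(\lambda)^*=\lambda^{-1}P^-$.
\end{prop}
\begin{proof}
By Lemma \ref{abel}(b), $D(q)\subseteq\bigcap_a\K^a$, and this intersection is
$\Hs$ because $G$ is connected. The algebraic exterior algebra over
$pe^{-p}\C[p]\otimes V_\C$ is dense in $\K$, lies in $D(q_m)$, and consists of
polynomial vectors. It is stable under averaging over $G$. Its singlets are
therefore dense in $\Hs$, and they lie in $D(q)$ by Lemma \ref{abel}(b).
Clearly $q(\Om)=0$.

The remaining assertions can be checked on each summand of (\ref{q}), and they
are evident for $q_m$. Let $S$ be $e^{itP^+}$, $D(\lambda)$ or $\Theta$. Then
$S$ preserves $\K^a$. It transforms the Weyl operators (\ref{Weyl}) as
$\Gamma(s)\otimes1$ does, where $(s\phi)(p)$ is, respectively,
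$e^{itp}\phi(p)$, $\lambda^{1/2}\phi(\lambda p)$ or $\phi(p)$. The Weyl
operators act irreducibly on $\Gamma(\hf)$, so $S=\Gamma(s)\otimes S'$ on
$\K^a$ for some unitary $S'$. Thus $\dG(1/p)\otimes1$ transforms as claimed.
\end{proof}

So the restriction to singlets need not be imposed: every other vector has
infinite energy. The proposition also shows that the operators
\[
 U(y)\defi e^{i(y^-P^++y^+P^-)}
\]
and $D(\lambda)$ generate a continuous unitary representation $U$ of the
connected Poincar\'e group on $\Hs$. Here $D(\lambda)$ represents the boost
$(x^+,x^-)\mapsto(\lambda^{-1}x^+,\lambda x^-)$.

\subsection{Causality}

\begin{lemma}
\label{each}
The forms $q_m$ and $q^a_2$ are causal for $(\M,\Om)$.
\end{lemma}
\begin{proof}
Let $t\geq0$. Conjugation by $\Gamma(e^{-itm^2/2p})$ sends $\psi(f)$ to
$\psi(f_t)$, where $\hat f_t(p)=e^{-itm^2/2p}\hat f(p)$ for $p\in\R$. The
multiplier is bounded and analytic in the upper half-plane. By the
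Paley--Wiener theorem, $f_t$ is supported in $[0,\infty)$ if $f$ is. So this
conjugation is an endomorphism of $\M$, and $q_m$ is causal.

Now fix $a\in j$, and let $G_a$ be the closure of $\exp(\R X^a)$ in $G$. Its
invariant vectors form the space $\K^a$. Let $\mathcal E:\M\to\M^{G_a}$ be the
average over $G_a$, so that $\mathcal E(A)\Om$ is the projection of $A\Om$ onto
$\K^a$. Since $\Om$ is separating, restriction to $\K^a$ is an isomorphism
$\rho$ of $\M^{G_a}$ onto a von Neumann algebra $\N$.

If $f$ is supported in $\R_+$, then $e^{iJ^a(f)}\in\M^{G_a}$. If $f$ is
supported in $\R_-$, this operator is even and so commutes with $\M$. By
(\ref{Weyl}),
\[
 \Rc_+\otimes1\ \subseteq\ \N\ \subseteq\ (\Rc_-\otimes1)'
 =\Rc_+\,\overline\otimes\,B(\ker Q^a).
\]
The splitting theorem of Ge and Kadison \cite{GK} states that, if $\Rc$ is a
factor and $\mathcal S$ a von Neumann algebra, every von Neumann algebra
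between $\Rc\otimes1$ and $\Rc\,\overline\otimes\,\mathcal S$ has the form
$\Rc\,\overline\otimes\,\mathcal S_0$. Hence
$\N=\Rc_+\,\overline\otimes\,\mathcal S_0$.

By Lemma \ref{abel}, the unitary group of $q^a_2$ on $\K^a$ is
$T_t=\Gamma(e^{-itk_j/p})\otimes1$. It fixes $\Om$, and
$T_t\N T_t^*\subseteq\N$ by (\ref{LWe}). Therefore
\[
 \Phi\defi\rho^{-1}\circ\mathrm{Ad}\,T_t\circ\rho\circ\mathcal E
\]
is a unital completely positive map of $\M$ into itself. It satisfies
$\Phi(A)\Om=T_t\,\mathcal E(A)\Om$, as required.
\end{proof}

\begin{prop}
\label{wedge}
$U(y)\,\B(\R_+)\,U(y)^*\subseteq\B(\R_+)$ for every $y\in\overline W$.
\end{prop}
\begin{proof}
The energy form is causal by Lemma \ref{each} and Theorem \ref{sum}. By
Proposition \ref{ham}, Lemma \ref{endo} applies and gives the assertion for
$y^-=0$, $y^+\leq0$. Translation along the light front by $y^-\geq0$ maps
$\B(\R_+)$ onto its subalgebra $\B((y^-,\infty))$.
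\end{proof}

\subsection{Local algebras}

To the wedges and double cones we assign the algebras
\begin{align*}
 \A(W+y)&\defi U(y)\,\B(\R_+)\,U(y)^*,\qquad
 \A(W'+y)\defi\A(W+y)^\natural,\\
 \A(\dc)&\defi\A(W+y_1)\cap\A(W'+y_2),\qquad\dc=(W+y_1)\cap(W'+y_2).
\end{align*}

\begin{teo}
\label{net}
For all $G$, $V$, $m$ and $g_j$ as in Section \ref{A}, the correspondence
$K\ni\dc\mapsto\A(\dc)$ has the following properties.\\
(a) It preserves inclusions, and $\A(\dc_1)\subseteq\A(\dc_2)^\natural$ when
$\dc_1$ and $\dc_2$ are spacelike separated.\\
(b) It is covariant under $U$. The translations have their spectrum in the
closed forward light cone, and their invariant vectors are the multiples of
$\Om$.\\
(c) $\Om$ is cyclic and separating for every $\A(\dc)$.\\
(d) The algebra of a wedge is generated by the algebras of the double cones in
it, and its modular group consists of the boosts preserving the wedge.\\
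(e) Haag duality holds: $\A(\dc)^\natural$ is generated by the algebras of the
double cones spacelike to $\dc$.
\end{teo}
\begin{proof}
(a) By Proposition \ref{wedge}, the algebras of the translates of $W$ are
ordered like the wedges. Taking graded commutants, the same holds for the
translates of $W'$. An inclusion of double cones implies the inclusion of both
their defining wedges, which gives the first assertion. Two spacelike separated
double cones lie in a pair of wedges $W+y$ and $W'+y$, which gives the second.

(b) The dilations preserve $\B(\R_+)$, and $U$ commutes with $\Theta$. This
gives covariance. Both $P^+$ and $P^-$ are positive, and $\ker P^+=\C\Om$.

(c) After a translation we may assume $y_2^+\leq0\leq y_1^+$. By Proposition
\ref{wedge},
\[
 \B((y_1^-,\infty))\subseteq\A(W+y_1),\qquad
 \A(W+y_2)\subseteq\B((y_2^-,\infty)).
\]
Since the algebras of disjoint intervals commute in the graded sense, we obtain
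\begin{equation}
\label{seg}
 \B((y_1^-,y_2^-))\subseteq\A(\dc).
\end{equation}
So $\Om$ is cyclic for $\A(\dc)$. It is separating, because it is separating
for $\A(W+y_1)$.

(d) The modular operator and conjugation of $(\M,\Om)$ commute with $G$ and
restrict on $\Hs$ to those of $(\B(\R_+),\Om)$. This identifies the modular
group. It also gives $\B(\R_+)'=(\M')^G|_\Hs$, so $\A(W')=\B(\R_-)$ by
(\ref{dual}). Since averaging over $G$ is a normal map, $\B(\R_+)$ is generated
by the algebras $\B((0,r))$ with $r>0$, and $\B(\R_-)$ by the $\B((-r,0))$. By
(\ref{seg}), with $y_1=0$ or $y_2=0$, these lie in algebras of double cones
contained in $W$ or $W'$ respectively.

(e) By definition $\A(\dc)^\natural=\A(W'+y_1)\vee\A(W+y_2)$. These two wedges
make up the causal complement of $\dc$, so the assertion follows from (d).
\end{proof}

The even parts of the $\A(\dc)$, acting on the even part of $\Hs$, form a
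Haag--Kastler net in the usual sense. It satisfies (a)--(c) with ordinary
commutants.

\begin{oss}
Defining local algebras as intersections of wedge algebras goes back to
Borchers \cite{Bor}. It underlies the construction of integrable models by
Lechner \cite{Lec} and, using the endomorphisms of \cite{LW}, by Tanimoto
\cite{Tan}. The hard step there is to show that the intersections are large.
Here that step is (\ref{seg}), because we start from algebras localized on the
horizon of the wedge. The passage in the opposite direction, from a net to a
conformal net on a horizon, is studied in \cite{GLRV}.
\end{oss}

\subsection{Colour on lightlike segments}

The free net $\B$ served as a starting point. We now show that it can be
recovered from $\A$ alone.

\begin{prop}
\label{ray}
For every bounded interval $I=(r_1,r_2)$ of the light front,
\[
 \bigcap_{\dc\supset\overline I}\A(\dc)=\B(I).
\]
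\end{prop}
\begin{proof}
The inclusion $\supseteq$ follows from (\ref{seg}). Let $A$ be a homogeneous
element of the intersection. Letting the corners of $\dc$ tend to the endpoints
of $I$, and using the continuity of $U$, we find
$A\in\B((r_1,\infty))\cap\B((r_2,\infty))^\natural$. So $A$ is the restriction
of a homogeneous $\tilde A\in\F((r_1,\infty))^G$. The graded commutator of
$\tilde A$ with an element of $\F((r_2,\infty))^G$ lies in $\F((r_1,\infty))$
and annihilates $\Om$, so it vanishes. The graded commutators of $\tilde A$
with $\F((-\infty,r_1))$ vanish too.

Choose nonzero continuous functions $f_1,f_2\geq0$ supported in $(1,2)$ and
$(-2,-1)$, and put $f_i^\lambda(x)=\lambda^{-1/2}f_i(x/\lambda)$. These tend
weakly to $0$ as $\lambda\to\infty$. Normal ordering then shows that, weakly,
\[
 \psi(f_1^\lambda\otimes v')\,\psi(f_2^\lambda\otimes v)\to\kappa\la v',v\ra1,
 \qquad \kappa=\frac1{2\pi i}\iint\frac{f_1(x)f_2(x')}{x-x'}\,dx\,dx'\neq0 .
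\]
Let $v_\alpha$ be an orthonormal basis of $V$, and let
$f\in L^2((r_2,\infty))$ be real. For large $\lambda$ the odd operator
\[
 \Big(\sum_\alpha\psi(f\otimes v_\alpha)\,\psi(f_1^\lambda\otimes v_\alpha)\Big)
 \,\psi(f_2^\lambda\otimes v)
\]
is the product of an element of $\F((r_2,\infty))^G$ and an element of
$\F((-\infty,r_1))$. Its graded commutator with $\tilde A$ therefore vanishes.
The same then holds for its weak limit $\kappa\,\psi(f\otimes v)$. Hence
$\tilde A\in\F(\R\setminus\overline I)^\natural=\F(I)$.
\end{proof}

Thus the restriction of $\A$ to the light front is the fixed point net of free
quarks under the global group $G$, whatever the masses and couplings. The
coloured subspaces of $\K$ carry representations of this restriction, although
they contain no nonzero vector of finite energy. This is a counterpart, on
lightlike segments, of Buchholz's proposal to recover confined colour from the
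short distance limit of the observables \cite{Buc}.

\section{The mass spectrum}
\label{D}

The squared mass operator is $M^2\defi2P^+P^-$. We bound it from below by
comparing the three forms
\[
 q_{s,j}\defi\sum_{a\in j}q^a_s,\qquad s=0,1,2,
\]
on $\Hs$, where they are closed by Lemma \ref{abel}(a). The first is controlled
by $P^+$ and the third by $P^-$. The second plays the part of a particle
number, and the main point is that it has a spectral gap.

\subsection{Two estimates}

\begin{lemma}
\label{mom}
For every $\xi\in\Hs$ in the domain of $P^+$,
\[
 \sum_j\frac{q_{0,j}(\xi)}{k_j+h_j}\leq\la\xi,P^+\xi\ra .
\]
\end{lemma}
\begin{proof}
Let $\xi$ be a polynomial singlet. By (\ref{Jp}), (\ref{Lag}) and (\ref{Sug}),
\begin{align*}
 q_{0,j}(\xi)&=\sum_{a\in j}\sum_{n\geq1}
 \big(\|J^a_n\xi\|^2-\mathrm{Re}\la J^a_n\xi,J^a_{n+1}\xi\ra\big)\\
 &=(k_j+h_j)\,\la\xi,\big(L^j_0-\tfrac12(L^j_1+L^j_{-1})\big)\xi\ra .
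\end{align*}
The inequality now follows from (\ref{Pplus}) and the positivity of
$L'_0-\frac12(L'_1+L'_{-1})$. The polynomial singlets are a core for $P^+$ on
$\Hs$, and closed positive forms are lower semicontinuous. So the inequality
extends to the whole domain.
\end{proof}

On polynomial vectors define the positive operators
\[
 N_j\defi\sum_{a\in j}\sum_{n\geq1}\frac1n\,J^a_{-n}J^a_n .
\]
They commute with one another, with $G$ and with $L_0$.

\begin{prop}
\label{Boch}
For every polynomial singlet $\xi$,
\[
 \|N_j\xi\|^2\geq(k_j+2h_j)\,\la\xi,N_j\xi\ra .
\]
\end{prop}
\begin{proof}
We omit $j$ and sum over repeated colour indices. Mode indices run over the
positive integers, and all the sums are finite. Put
\[
 w_n\defi\la J^a_n\xi,J^a_n\xi\ra,\qquad A^{ab}_{ln}\defi J^a_lJ^b_n\xi,\qquad
 B^{ab}_{ln}\defi if^{abc}J^c_{l+n}\xi=A^{ab}_{ln}-A^{ba}_{nl}.
\]
We regard $A_{ln}$ and $B_{ln}$ as vectors with components indexed by $(a,b)$,
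and set $\beta_{ln}\defi\mathrm{Re}\la B_{ln},A_{ln}\ra$. Since
$B^{ba}_{nl}=-B^{ab}_{ln}$, we have
\begin{equation}
\label{beta}
 \beta_{ln}+\beta_{nl}=\|B_{ln}\|^2=2h\,w_{l+n}.
\end{equation}
Now
\[
 \|N\xi\|^2=\sum_{l,n}\frac1{ln}\la J^a_l\xi,J^a_lJ^b_{-n}J^b_n\xi\ra .
\]
Commuting $J^a_l$ past $J^b_{-n}$ by (\ref{KM}) and taking real parts, we get
\begin{equation}
\label{b1}
 \|N\xi\|^2=k\sum_n\frac{w_n}n
 +\sum_{l,n}\frac{\|A_{ln}\|^2-\beta_{ln}+\mathrm{Re}\,t_{ln}}{ln},
\end{equation}
where $t_{ln}\defi if^{abc}\la J^a_l\xi,J^c_{l-n}J^b_n\xi\ra$. The antisymmetry
of $f^{abc}$ gives
\[
 t_{nl}=\overline{t_{ln}},\qquad t_{l+n,n}=\la B_{ln},A_{ln}\ra .
\]
As $\xi$ is a singlet, $J^c_0J^b_n\xi=if^{cbd}J^d_n\xi$, and so $t_{nn}=2hw_n$.
Writing $\tau\defi n/(l+n)$, we obtain
\[
 \sum_{l,n}\frac{\mathrm{Re}\,t_{ln}}{ln}
 =2h\sum_n\frac{w_n}{n^2}+\sum_{l,n}\frac{2(1-\tau)\beta_{ln}}{ln}.
\]
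Insert this in (\ref{b1}) and complete the square:
\begin{align*}
 \|N\xi\|^2={}&k\sum_n\frac{w_n}n+2h\sum_n\frac{w_n}{n^2}
 +\sum_{l,n}\frac{\|A_{ln}-\tau B_{ln}\|^2}{ln}\\
 &+\sum_{l,n}\frac{\beta_{ln}-\tau^2\|B_{ln}\|^2}{ln}.
\end{align*}
Exchanging $l$ and $n$ replaces $\tau$ by $1-\tau$. Symmetrizing the last sum
and using (\ref{beta}), we find that it equals
\[
 \sum_{l,n}\frac{\tau(1-\tau)}{ln}\,2h\,w_{l+n}
 =2h\sum_{l,n}\frac{w_{l+n}}{(l+n)^2}=2h\sum_n\frac{n-1}{n^2}\,w_n .
\]
Since $\sum_nw_n/n=\la\xi,N\xi\ra$, we arrive at the identity
\begin{equation}
\label{Nak}
 \|N\xi\|^2=(k+2h)\la\xi,N\xi\ra
 +\sum_{l,n}\frac1{ln}\Big\|A_{ln}-\frac n{l+n}B_{ln}\Big\|^2 ,
\end{equation}
which implies the assertion.
\end{proof}

\begin{oss}
Equation (\ref{Nak}) is a Bochner formula. It is a version, in low degree, of
the Nakano identity for loop algebras due to Teleman \cite{Tel}; we have
included a direct proof for completeness. The combination $k+2h$ also occurs in
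the work of Karabali, Kim and Nair on three-dimensional gauge theory
\cite{KKN}. What is new here is the application to the light-front Hamiltonian.
\end{oss}

\subsection{The mass gap}

Let $\Hs_0$ be the closure of the space of polynomial singlets annihilated by
all the $J^a_n$ with $n\geq1$. This is the vacuum space of the chiral coset
theory. Define $\mu>0$ by
\begin{equation}
\label{mu}
 \mu^2\defi\min_j\ \frac{g_j^2}\pi\,\frac{(k_j+2h_j)^2}{k_j+h_j}.
\end{equation}
Orthogonal complements below are taken in $\Hs$.

\begin{teo}
\label{gap}
The net $\A$ has the following spectral properties.\\
(a) $M^2\geq4m_0^2$ on $\Om^\perp$.\\
(b) If the central charge $c'$ of (\ref{coset}) vanishes, then
$M^2\geq4m_0^2+\mu^2$ on $\Om^\perp$.\\
(c) If $m=0$, then $M^2=0$ on $\Hs_0$ and $M^2\geq\mu^2$ on $\Hs_0^\perp$. In
this case the theory has a mass gap if, and only if, $c'=0$.
\end{teo}
\begin{proof}
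On polynomial vectors, the operator $k_j\,\dG(1)\otimes1$ of Lemma
\ref{abel}(a) is $\sum_nJ^a_{-n}J^a_n/n$. It is therefore reduced by the
eigenspaces of $L_0$. Consequently, if $\xi=\sum_r\xi_r$ is the decomposition
of a vector of $\Hs$ into eigenvectors of $L_0$, then
$q_{1,j}(\xi)=\sum_r\la\xi_r,N_j\xi_r\ra$.

The $N_j$ can be diagonalized simultaneously on each eigenspace of $L_0$ in
$\Hs$. By Proposition \ref{Boch}, every nonzero eigenvalue of $N_j$ there is at
least $k_j+2h_j$. The joint null vectors span a dense subspace of $\Hs_0$. So,
with $E$ the projection onto $\Hs_0^\perp$,
\begin{equation}
\label{g1}
 \sum_j\frac{g_j\,q_{1,j}(\xi)}{\sqrt{\pi(k_j+h_j)}}\geq\mu\,\|E\xi\|^2,
 \qquad\xi\in\Hs,
\end{equation}
and the left hand side vanishes on $\Hs_0$.

Let $\xi\in\Om^\perp$ be a unit vector in the domains of $P^+$ and $P^-$. The
Cauchy--Schwarz inequality applied to (\ref{qs}) gives
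$q_{1,j}(\xi)^2\leq q_{0,j}(\xi)\,q_{2,j}(\xi)$. Using Lemma \ref{mom}, the
Cauchy--Schwarz inequality in $j$, and (\ref{g1}), we get
\[
 \la\xi,P^+\xi\ra\sum_j\frac{g_j^2}\pi\,q_{2,j}(\xi)
 \geq\Big(\sum_j\frac{g_j\,q_{1,j}(\xi)}{\sqrt{\pi(k_j+h_j)}}\Big)^2
 \geq\mu^2\|E\xi\|^4 .
\]
Since $V$ has no invariant vector, the quark number $\dG(1)$ is at least $2$ on
$\Om^\perp$. The Cauchy--Schwarz inequality, now in the fermionic Fock space,
gives
\[
 2\la\xi,P^+\xi\ra\,q_m(\xi)\geq m_0^2\,\|\dG(1)^{1/2}\xi\|^4\geq4m_0^2 .
\]
Adding the last two inequalities, we obtain
\begin{equation}
\label{g2}
 2\,\la\xi,P^+\xi\ra\,\la\xi,P^-\xi\ra\geq4m_0^2+\mu^2\|E\xi\|^4 .
\end{equation}

Let $(p^+,p^-)$ be a point of the joint spectrum of $(P^+,P^-)$ on a closed
translation invariant subspace of $\Om^\perp$. That subspace contains unit
vectors with spectral support in arbitrarily small neighbourhoods of the point.
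For these the left hand side of (\ref{g2}) tends to $2p^+p^-$. Taking the
subspace $\Om^\perp$ proves (a).

If $c'=0$, then $L_0=\sum_jL^j_0$ vanishes on $\Hs_0$. So $\Hs_0=\C\Om$ and
$E\xi=\xi$ in (\ref{g2}), which proves (b).

Finally let $m=0$. By (\ref{qs}), the forms $q_{2,j}$ and $q_{1,j}$ have the
same null vectors, so $\ker P^-=\Hs_0$. Hence $\Hs_0^\perp$ is translation
invariant, and (\ref{g2}) gives $M^2\geq\mu^2$ on it. If $c'>0$, then
$L'_{-2}\Om$ is a nonzero vector of $\Hs_0$ orthogonal to $\Om$, so there is no
gap. Together with (b), this proves (c).
\end{proof}

For $G=U(1)$ and one massless Dirac field of unit charge, $k=1$ and $h=0$. Then
$\mu^2=g^2/\pi$ is the exact squared mass of the Schwinger boson, so the bound
is attained. Non-Abelian theories with $c'=0$ include $U(n)$ with one
fundamental Dirac quark, $SO(n)$ with one vector Majorana quark, $SU(2)$ with
one Majorana quark of spin $2$, and every simple group with one adjoint
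Majorana quark. In the last case the gap can be located quite closely.

\begin{cor}
Let $G$ be simple, $V=\gf$ and $m=0$. The bottom $M_0^2$ of the spectrum of
$M^2$ on $\Om^\perp$ satisfies
\[
 \frac92\,\frac{g^2h}\pi\ \leq\ M_0^2\ \leq\ 6\,\frac{g^2h}\pi .
\]
\end{cor}
\begin{proof}
Here $k=h$, so $c'=0$ and the lower bound is Theorem \ref{gap}(b). Let $\xi$ be
the three-quark unit vector with wave function proportional to
$f^{abc}e^{-p_1-p_2-p_3}$. It is a singlet with $L_0\xi=\frac32\xi$. Hence
$J^a_n\xi=0$ for $n\geq2$, and $\sum_a\|J^a_1\xi\|^2=\frac32(k+h)=3h$ by
(\ref{Sug}). Therefore
\[
 2q(\xi)=\frac{g^2}\pi\,3h\int_0^\infty4e^{-2p}\,dp=\frac{6g^2h}\pi .
\]
In the state $\xi$ the total momentum has density $4p^2e^{-2p}$, so
$\|(P^+)^{-1/2}\xi\|=1$. On $\Om^\perp$ we have $2P^-\geq M_0^2(P^+)^{-1}$ in
the sense of forms, and the upper bound follows.
\end{proof}

\begin{oss}
Numerical diagonalization for $SU(n)$ gives $M_0^2\approx5.7\,g^2h/\pi$
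\cite{BDK,DKLP}. The condition $c'=0$ is due to Delmastro, Gomis and Yu
\cite{DGY}, who built on \cite{KS} and also listed its solutions. They obtain
it as the condition for the absence of massless states. That absence does not
by itself prevent the mass spectrum from accumulating at zero, and Theorem
\ref{gap} excludes this. When $m=0$ and $c'>0$, the light front does not
register the massless modes moving parallel to it. The net $\A$ then contains
one chiral half of the massless sector; according to \cite{KS}, the other half
decouples.
\end{oss}

\section{Conclusions and outlook}

Two-dimensional chromodynamics, defined by its light-front Hamiltonian, is a
local relativistic quantum field theory in the algebraic sense. This holds in
infinite volume and at every coupling. Its vectors of finite energy are colour
singlets, its lightlike segments carry the gauge invariant part of the free
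quark field, and its mass gap obeys explicit bounds. The structural questions
raised in \cite{RR} can now be put to a definite family of non-Abelian nets.

Several problems remain. We have not identified these nets with continuum
limits of lattice theories, and we have constructed one vacuum of each theory
without classifying the others. We have not examined the time-slice and split
properties, nor proved the existence of the isolated mass shells needed for
scattering theory. It would also be interesting to compute the $1$--cohomology
of $K$ with values in $\A$, and to compare it with that of the poset of
lightlike segments, where colour is visible. Finally, Theorem \ref{sum} makes
no reference to the dimension of spacetime, but our decomposition of the
Hamiltonian into solvable causal pieces does. It relies on the absence of
transverse gluons.

\end{document}
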